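\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand\Re{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[An Elementary Proof of the Product Law]{An Elementary Proof of the Limit Law for Products of Independent Non-Hermitian Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
O'Rourke and Soshnikov proved that the empirical spectral distribution of a normalized product of $m$ independent $n\times n$ matrices with i.i.d.\ centered entries converges almost surely to the $m$-th power of the circular law, provided the entries have a finite moment of order $2+\eta$. We give a short and elementary proof, which needs only a finite variance and allows discrete entries. It uses neither Littlewood--Offord theory nor the limiting distribution of the singular values. The case $m=1$ is the strong circular law.
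\end{abstract}

\maketitle

\section{Introduction and Formulation of Results}

The eigenvalues of a non-Hermitian random matrix $X$ are usually located through the function $\ln|\det(X-zI)|$. This leads to two tasks. One has to find the limiting distribution of the singular values of $X-zI$, and one has to show that the smallest of them are not too small. For products of matrices with i.i.d.\ entries, we show that the first task can be skipped and that the second has an elementary solution.

\subsection{The Circular Law}

\begin{definition}
The \emph{empirical spectral distribution} (ESD) of an $n\times n$ matrix $X$ is the probability measure $\mu_X=\frac1n\sum_{k=1}^n\delta_{\lambda_k}$, where $\lambda_1,\ldots,\lambda_n$ are the eigenvalues of $X$, listed with multiplicity.
\end{definition}

Suppose the entries of $\sqrt n X$ are i.i.d.\ with mean zero and variance one. The circular law states that $\mu_X$ tends almost surely to the uniform distribution on the unit disk. Following Girko \cite{girko}, Bai \cite{bai} and many others (see the survey \cite{bc}), Tao and Vu proved it first under a $(2+\eta)$-th moment \cite{tv08} and then in general \cite{tv10}. Their bound on the least singular value rests on inverse Littlewood--Offord theory.

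Several later papers aim at simpler arguments. Jain \cite{jain} gave a combinatorial proof of such a bound. Sah, Sahasrabudhe, and Sawhney \cite{sss} obtained convergence in probability for sparse matrices by exposing rows and columns in turn. A preprint of Bai and Hu \cite{baihu} proposes a shortening of Bai's argument for a single matrix. Recently, Han and Song \cite{hs} proved the circular law for doubly stochastic variance profiles by comparing $|\det(X-zI)|^2$ with its mean. They impose a continuity condition on the entries which excludes atoms.

\subsection{Main Results}

Burda, Janik, and Waclaw \cite{bjw} found the limiting spectrum of a product of independent Gaussian matrices. For general entries, G\"otze and Tikhomirov \cite{gt} proved convergence of the expected ESD, and O'Rourke and Soshnikov \cite{os} proved almost sure convergence. We prove the theorem of \cite{os} in the following form.

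\begin{theorem}\label{thm:main}
Fix $m\ge1$ and $\sigma_1,\ldots,\sigma_m>0$, and put $\sigma=\sigma_1\cdots\sigma_m$. Let $\xi$ be a complex random variable with $\E\xi=0$ and $\E|\xi|^2=1$. For each $n$, let $X_1,\ldots,X_m$ be independent $n\times n$ matrices, the entries of $X_a$ being i.i.d.\ copies of $\sigma_a\xi/\sqrt n$. Then, with probability $1$, the ESD of $X=X_1\cdots X_m$ converges weakly as $n\to\infty$ to the distribution with density
\begin{equation}\label{density}
\rho(z)=\begin{cases}\frac1{m\pi}\,\sigma^{-2/m}|z|^{2/m-2},&|z|\le\sigma,\\ 0,&|z|>\sigma.\end{cases}
\end{equation}
\end{theorem}

\begin{remark}
In \cite{os} it is assumed in addition that $\E|\xi|^{2+\eta}<\infty$ and that the real and imaginary parts of $\xi$ are independent. We make no assumption on the joint law of the matrices for different $n$. Since the limit has a density, the distribution functions converge uniformly as well.
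\end{remark}

\begin{remark}
The proof in \cite{os} derives a cubic equation for a Stieltjes transform, extracts a rate of convergence from it, and invokes the least singular value theorem of \cite{tv08}. Extensions to other models appear in \cite{orsv,gkt}. The shortest earlier route we know for arbitrary entries is to iterate the universality theorem of Bordenave \cite{bordenave}. That theorem relies on the singular value bounds of \cite{tv08,tv10} and on a limit theorem of Dozier and Silverstein, and the limit must still be identified afterwards. The closest work in method is \cite{hs}. Applied to the matrix \eqref{def-Y} below, it yields Theorem \ref{thm:main} when $\sup_w\Prob(|\xi-w|\le x)=O(x^\beta)$ for some $\beta>0$, but it does not cover, for instance, random signs.

The proof below uses none of these results. Apart from textbook linear algebra and analysis, it quotes only McDiarmid's inequality.
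\end{remark}

\section{Notation and Setup}

Dividing $X_a$ by $\sigma_a$ divides the eigenvalues of $X$ by $\sigma_a$, so we take all $\sigma_a=1$. Put $N=mn$. As in \cite{bjw,os}, we work with the $N\times N$ matrix
\begin{equation}\label{def-Y}
Y=\begin{pmatrix}0&X_1&&\\ &\ddots&\ddots&\\ &&0&X_{m-1}\\ X_m&&&0\end{pmatrix},
\end{equation}
where $Y=X_1$ if $m=1$. Split $\{1,\ldots,N\}$ into consecutive blocks $J_1,\ldots,J_m$ of size $n$, indexed modulo $m$. The rows of $Y$ are independent. If $j\in J_a$, then row $j$ has i.i.d.\ entries in $J_{a+1}$ and zeros elsewhere, and we say that it is \emph{supported on} $J_{a+1}$.

Define the logarithmic potentials
\[
U_n(z)=\frac1N\ln|\det(Y-zI)|^2,\qquad
U(z)=\begin{cases}|z|^2-1,&|z|\le1,\\ \ln|z|^2,&|z|>1.\end{cases}
\]
In the sense of distributions, $\Delta U_n=4\pi\mu_Y$ and $\Delta U=4\pi\mu_\circ$, where $\mu_\circ$ is the uniform distribution on the unit disk. Section \ref{section:proof} reduces the theorem to the next lemma, which is proved in Section \ref{section:potential}.

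\begin{lemma}[Convergence of the potential]\label{lemma:potential}
For almost every $z\in\C$, we have $U_n(z)\to U(z)$ with probability $1$.
\end{lemma}

\section{Proof of Theorem \ref{thm:main}}\label{section:proof}

This step is standard; compare \cite[Theorem 2.1]{tv10} and \cite[Section 3]{os}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lemma:potential} and Fubini's theorem, with probability $1$ we have $U_n\to U$ almost everywhere. Fix such an outcome and a disk $\mathcal D\subset\C$. The norm in $L^2(\mathcal D)$ of
\[
z\mapsto\ln\frac{|z-\lambda|^2}{1+|\lambda|^2}
\]
is bounded uniformly in $\lambda\in\C$. Averaging over the eigenvalues of $Y$ shows that $U_n-c_n$ is bounded in $L^2(\mathcal D)$, where $c_n=\int\ln(1+|\lambda|^2)\,\ud\mu_Y(\lambda)$. By Fatou's lemma, no subsequence of $c_n$ tends to infinity. So $U_n$ is bounded in $L^2(\mathcal D)$, hence uniformly integrable, and $U_n\to U$ in $L^1(\mathcal D)$. For every smooth compactly supported $f$ we get
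\[
\int f\,\ud\mu_Y=\frac1{4\pi}\int U_n\,\Delta f\,\ud^2z\longrightarrow\frac1{4\pi}\int U\,\Delta f\,\ud^2z=\int f\,\ud\mu_\circ .
\]
Since $\mu_\circ$ is a probability measure, $\mu_Y\to\mu_\circ$ weakly.

The matrix $Y^m$ is block diagonal. Its blocks are the cyclic rearrangements of the product $X_1\cdots X_m$, and these all have the same characteristic polynomial. Thus $\mu_X$ is the image of $\mu_Y$ under $z\mapsto z^m$, and it converges to the image of $\mu_\circ$. This image is rotation invariant and gives mass $x^{2/m}$ to $\{|z|\le x\}$ for $x\le1$, so its density is \eqref{density}.
\end{proof}

\section{Proof of Lemma \ref{lemma:potential}}\label{section:potential}

Fix $z\ne0$, and set
\[
R=Y-zI,\qquad t=n^{-1/8},\qquad F=\det(R^*R+tI)=\det(RR^*+tI).
\]
The proof has four steps.
\begin{enumerate}
\item Expanding the determinant gives $\E|\det R|^2=e^{NU(z)+o(N)}$. This identifies the limit and bounds $U_n(z)$ from above.
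\item Integrating one row at a time gives $\E F\cdot\E F^{-1}\le e^{o(N)}$. This bounds $F$ from below.
\item Few singular values of $R$ are small.
\item For almost every $z$, none of them is extremely small. Together with step (3), this lets us replace $F$ by $|\det R|^2$.
\end{enumerate}

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean and operator norms, $e_j$ for the coordinate column vectors, and $x_+=\max(x,0)$. The constants $C$, the implied constants, and the meaning of ``large $n$'' in probability bounds depend only on $m$, $z$, and the law of $\xi$.

Let $r_1,\ldots,r_N$ be the rows of $R$ and $s_1,\ldots,s_N$ its singular values. Let $R_j$ be $R$ with row $j$ deleted, and put
\[
F_j=\det(R_jR_j^*+tI),\qquad Q_j=t(R_j^*R_j+tI)^{-1},\qquad q_j=t+r_jQ_jr_j^*.
\]
Then $0\le Q_j\le I$, and $F_j$ and $Q_j$ do not depend on $r_j$. We have
\begin{equation}\label{row-identities}
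F=F_j\,q_j,\qquad\qquad \sum_{j=1}^N\frac t{q_j}=\sum_{i=1}^N\frac t{t+s_i^2}.
\end{equation}
The first identity is the formula for the determinant of a rank one perturbation, because $R^*R=R_j^*R_j+r_j^*r_j$ and $\det(R_j^*R_j+tI)=tF_j$. By Cramer's rule, $1/q_j=F_j/F$ is then the $j$-th diagonal entry of $(RR^*+tI)^{-1}$, which gives the second.

\subsection{Second Moment of the Determinant}

The following computation is classical. Its use for identifying the limiting potential is the starting point of \cite{hs}.

\begin{lemma}\label{lemma:mean}
We have $\frac1N\ln\E|\det R|^2\to U(z)$.
\end{lemma}

\begin{proof}
Summing over subsets $S\subset\{1,\ldots,N\}$ and permutations $\pi$ of $S$,
\[
\det R=\sum_{S,\pi}\operatorname{sgn}(\pi)(-z)^{N-|S|}\prod_{i\in S}Y_{i,\pi(i)}.
\]
Distinct terms are orthogonal, since some centered entry occurs in exactly one of the two. A term vanishes identically unless $\pi$ maps $S\cap J_a$ onto $S\cap J_{a+1}$ for every $a$. These sets then have a common size $k$, and there are $\big(\binom nk k!\big)^m$ such pairs $(S,\pi)$. Hence
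\[
\E|\det R|^2=\sum_{k=0}^n\left(\binom nk\frac{k!}{n^k}|z|^{2(n-k)}\right)^m
=\sum_{l=0}^n\left(\frac{n!}{n^n}\cdot\frac{(n|z|^2)^l}{l!}\right)^m .
\]
The last sum is within a factor $n+1$ of its largest term, which has $l=\min(n,\lfloor n|z|^2\rfloor)$. If $|z|\ge1$, this term is $|z|^{2N}$. If $|z|<1$, it is $e^{N(|z|^2-1)+o(N)}$ by Stirling's formula.
\end{proof}

\subsection{Lower Bound for the Regularized Determinant}

Steps (2) and (3) both follow from one estimate for a single row. Put $\theta=\E\min(|\xi|^2,\sqrt n)$. Then $0<\theta\le1$, and $\theta\to1$ as $n\to\infty$.

\begin{lemma}\label{lemma:row}
Let $0\le Q\le I$ be deterministic, let $1\le j\le N$, and put $q=t+r_jQr_j^*$. Then
\begin{align}
\E(\theta\,\E q-q)_+&\le Cn^{-1/4},\label{row-tail}\\
\E q\cdot\E q^{-1}&\le\kappa_n:=\theta^{-1}(1+Cn^{-1/8}).\label{row-inverse}
\end{align}
\end{lemma}

\begin{proof}
Let row $j$ of $Y$ be supported on $J_b$, with entries $\xi_i/\sqrt n$. In the sums below, all indices run over $J_b$. We have
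\begin{equation}\label{row-mean}
\E q=t+|z|^2Q_{jj}+\frac1n\sum_iQ_{ii}.
\end{equation}
Since $\theta\le1$ and the diagonal of $Q$ is nonnegative, $q-\theta\,\E q$ is at least
\[
\frac1n\sum_iQ_{ii}\big(\min(|\xi_i|^2,\sqrt n)-\theta\big)
+\frac2n\sum_{i<l}\Re(Q_{il}\xi_i\bar\xi_l)
-\frac2{\sqrt n}\sum_i\Re(\bar zQ_{ij}\xi_i).
\]
Within each sum the terms are centered and uncorrelated. The columns of $Q$ have norm at most $1$, and $\E[\min(|\xi|^2,\sqrt n)^2]\le\sqrt n$. So the three parts have second moments at most $n^{-1/2}$, $4/n$, and $4|z|^2/n$, respectively. This proves \eqref{row-tail}.

Since $q\ge t$, we have $\theta(\E q)/q\le1+(\theta\,\E q-q)_+/t$. Taking expectations gives \eqref{row-inverse}.
\end{proof}

\begin{lemma}\label{lemma:negative}
We have $\E F^{-1}\le\kappa_n^N/\E F\le e^{-NU(z)+o(N)}$.
\end{lemma}

\begin{proof}
By Hadamard's inequality and the independence of the rows, $F$ and $F_j$ are integrable. Let $M_j=\E[F\mid r_1,\ldots,r_j]$, so that $M_0=\E F$ and $M_N=F$. By \eqref{row-identities},
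\[
M_j=c\,(t+r_jQr_j^*),
\]
where
\[
c=\E[F_j\mid r_1,\ldots,r_{j-1}],\qquad Q=c^{-1}\,\E[F_jQ_j\mid r_1,\ldots,r_{j-1}].
\]
The matrix $Q$ is a weighted average of matrices between $0$ and $I$, so $0\le Q\le I$. Applying \eqref{row-inverse} with $r_1,\ldots,r_{j-1}$ fixed gives
\[
\E[M_j^{-1}\mid r_1,\ldots,r_{j-1}]\le\kappa_nM_{j-1}^{-1}.
\]
The first inequality follows by iteration. The second follows from $\kappa_n\to1$, the bound $F\ge|\det R|^2$, and Lemma \ref{lemma:mean}.
\end{proof}

\subsection{Counting the Small Singular Values}

We use McDiarmid's inequality \cite{mcdiarmid}: if $T$ is a real function of $N$ independent random vectors, and changing any one of them changes $T$ by at most $c$, then
\[
\Prob(|T-\E T|\ge x)\le2e^{-2x^2/(Nc^2)}\qquad(x>0).
\]
This inequality and the cyclic symmetry of $Y$ are also used in \cite{os}. In place of the cubic equation derived there, a crude one-sided bound is enough for us.

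\begin{lemma}\label{lemma:count}
With probability $1$,
\[
\frac1N\sum_{i=1}^N\frac t{t+s_i^2}=O(n^{-1/16}).
\]
\end{lemma}

\begin{proof}
Let $P=t(R^*R+tI)^{-1}$ and $T_b=\frac1n\sum_{i\in J_b}P_{ii}$. The quantity to be bounded is $\frac1N\tr P$, the average of $T_1,\ldots,T_m$. A cyclic relabeling of the blocks preserves the law of $R$, so all the $T_b$ have the same mean $h$.

For each $j$, the matrix $Q_j-P$ has rank at most one and satisfies $0\le Q_j-P\le I$. Therefore
\begin{equation}\label{interlace}
0\le\frac1n\sum_{i\in J_b}(Q_j)_{ii}-T_b\le\frac1n .
\end{equation}
Since $Q_j$ does not depend on $r_j$, changing $r_j$ changes $T_b$ by at most $1/n$. Thus
\begin{equation}\label{concentration}
\Prob(|T_b-h|\ge x)\le2e^{-2nx^2/m},
\end{equation}
and in particular $\E|T_b-h|\le Cn^{-1/2}$.

Let row $j$ of $Y$ be supported on $J_b$, and let $\bar q_j$ be the conditional mean of $q_j$ given the other rows. By \eqref{row-mean} and \eqref{interlace}, $\bar q_j\ge T_b$. Hence
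\[
\theta h\le q_j+(\theta\bar q_j-q_j)_++|T_b-h|.
\]
Multiply by $t/q_j\le1$ and take expectations. Using \eqref{row-tail} conditionally on the other rows, we obtain
\[
\theta h\,\E[t/q_j]\le t+Cn^{-1/4}.
\]
By \eqref{row-identities}, the average of $\E[t/q_j]$ over $j$ is $h$. So $\theta h^2\le t+Cn^{-1/4}$, and $h=O(n^{-1/16})$. Now apply \eqref{concentration} with $x=n^{-1/16}$ and the Borel--Cantelli lemma.
\end{proof}

\subsection{Least Singular Value Bound}

\begin{theorem}[Least singular value at almost every shift]\label{thm:lsv}
For almost every $z\in\C$, with probability $1$, the matrix $Y-zI$ is invertible for all large $n$ and
\[
\ln\|(Y-zI)^{-1}\|\le2\ln^4N .
\]
\end{theorem}

The idea is as follows. If column $j$ of the resolvent is very long, then row $j$ of $Y$ nearly satisfies a linear equation determined by the other rows. For discrete entries, a single such equation may hold with constant probability, and this is where Littlewood--Offord theory normally enters. But the entries of the resolvent are rational functions. If the column is long at a typical point $z$, it is also long at $K$ nearby points, and the row nearly satisfies $K$ equations. These equations are independent because eigenvectors with distinct eigenvalues are independent. So the probability is exponentially small in $K$.

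We first make the independence of eigenvectors quantitative.

\begin{lemma}\label{lemma:independent}
Let $H\ge1$, let $A$ be a square matrix with $\|A\|\le H$, and let $\zeta_1,\ldots,\zeta_L\in\C$ satisfy $|\zeta_i|\le H$ and $|\zeta_i-\zeta_l|\ge1/H$ for $i\ne l$. Put $\Gamma=2L^2(2H^2)^L$. If $u_1,\ldots,u_L$ are unit vectors with $\|Au_i-\zeta_iu_i\|\le1/\Gamma$, then
\[
\sum_{i=1}^L|\alpha_i|\le\Gamma\,\Big\|\sum_{i=1}^L\alpha_iu_i\Big\|\qquad\text{for all }\alpha\in\C^L.
\]
\end{lemma}

\begin{proof}
Let $u=\sum_i\alpha_iu_i$, choose $k$ with $|\alpha_k|$ maximal, and put
\[
\ell(x)=\prod_{l\ne k}\frac{x-\zeta_l}{\zeta_k-\zeta_l}.
\]
Each factor, evaluated at $A$ or at any $\zeta_i$, has norm at most $2H^2$. Replacing $A$ by $\zeta_i$ in one factor at a time gives
\[
\|\ell(A)u_i-\ell(\zeta_i)u_i\|\le\frac{L(2H^2)^L}{\Gamma}=\frac1{2L}.
\]
Since $\ell(\zeta_k)=1$ and $\ell(\zeta_i)=0$ for $i\ne k$, it follows that $\|\ell(A)u-\alpha_ku_k\|\le|\alpha_k|/2$. Hence $|\alpha_k|\le2(2H^2)^L\|u\|$, and we conclude from $\sum_i|\alpha_i|\le L|\alpha_k|$.
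\end{proof}

Since $\xi$ is not constant, there are $\epsilon>0$ and $p<1$ such that
\begin{equation}\label{small-ball}
\Prob(|\xi-w|\le\epsilon)\le p\qquad\text{for all }w\in\C.
\end{equation}
Indeed, take two points of the support of $\xi$ and call their distance $5\epsilon$. Any disk of radius $\epsilon$ misses the $\epsilon$-neighborhood of one of them.

Recall that $z\ne0$, and set
\[
K=\lceil\ln^2N\rceil,\qquad\delta=e^{-\ln^4N},\qquad z_k=(1+kN^{-5})z\quad(1\le k\le K).
\]
Write $G(w)=(Y-wI)^{-1}$. Let $\mathcal E_j$ be the event that $\|Y\|\le N^2$ and that, for every $k\le K$, the inverse $G(z_k)$ exists and $\|G(z_k)e_j\|\ge1/\delta$.

\begin{lemma}\label{lemma:many-shifts}
For large $n$ and every $j$, we have $\Prob(\mathcal E_j)\le p^K$.
\end{lemma}

\begin{proof}
Let $y$ be row $j$ of $Y$, supported on $J_b$, and condition on all the other rows. We may assume that $\mathcal E_j$ holds for some value $y_0$ of $y$. Fix one such value and let $Y_0$ be the corresponding matrix. Column $j$ of the adjugate matrix $\adj(Y-z_kI)$ does not depend on $y$. It is nonzero, because $Y_0-z_kI$ is invertible. Normalize it to a unit vector $v_k$. On $\mathcal E_j$, the vector $v_k$ is proportional to $G(z_k)e_j$, so
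\begin{equation}\label{approx-eigen}
\|Yv_k-z_kv_k\|=\|G(z_k)e_j\|^{-1}\le\delta .
\end{equation}
This holds in particular for $Y_0$. Let $\Pi$ be the coordinate projection onto $J_b$. Subtracting, we find that on $\mathcal E_j$
\begin{equation}\label{equations}
|(y-y_0)\Pi v_k|=\|(Y-Y_0)v_k\|\le2\delta\qquad(1\le k\le K).
\end{equation}

\emph{The vectors $\Pi v_k$ are independent.} Let $\omega=e^{2\pi i/m}$, and let $D$ be the diagonal unitary matrix equal to $\omega^{a-b}$ on $J_a$. Then
\[
Y_0D=\omega DY_0,\qquad\Pi=\frac1m\sum_{l=0}^{m-1}D^l .
\]
By \eqref{approx-eigen}, $\|(Y_0-\omega^lz_kI)D^lv_k\|\le\delta$. For large $n$, the $mK$ numbers $\omega^lz_k$ are at least $N^{-6}$ apart. We apply Lemma \ref{lemma:independent} to the vectors $D^lv_k$ with $A=Y_0$, $L=mK$, and $H=N^6$. This is allowed for large $n$, since $\Gamma=e^{O(\ln^3N)}\le1/\delta$. Giving $D^lv_k$ the coefficient $\alpha_k/m$, we obtain
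\[
\sum_{k=1}^K|\alpha_k|\le\Gamma\,\Big\|\sum_{k=1}^K\alpha_k\Pi v_k\Big\|\qquad\text{for all }\alpha\in\C^K .
\]
So the span $W$ of the vectors $\Pi v_k$ has dimension $K$. By \eqref{equations}, on $\mathcal E_j$ we have
\begin{equation}\label{subspace}
|(y-y_0)w|\le2\delta\Gamma\|w\|\qquad\text{for all }w\in W.
\end{equation}

\emph{Each dimension of $W$ costs a factor $p$.} For $k=1,\ldots,K$ in turn, choose a nonzero $w_k\in W$ that vanishes at the coordinates $i_1,\ldots,i_{k-1}$. Let $i_k\in J_b$ be the position of a coordinate of $w_k$ of largest modulus, and scale $w_k$ so that this coordinate is $1$. The indices $i_k$ are distinct, and $\|w_k\|\le\sqrt n$. For large $n$, \eqref{subspace} implies
\[
|\sqrt n\,(y-y_0)w_k|\le2n\delta\Gamma\le\epsilon\qquad(1\le k\le K).
\]
Reveal the entries of $y$ outside $\{i_1,\ldots,i_K\}$ first, and then $y_{i_K},y_{i_{K-1}},\ldots,y_{i_1}$ in this order. The $k$-th inequality does not involve $y_{i_1},\ldots,y_{i_{k-1}}$. It confines $\sqrt n\,y_{i_k}$ to a disk of radius $\epsilon$ determined by the entries revealed earlier. By \eqref{small-ball}, all $K$ inequalities hold with probability at most $p^K$.
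\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lsv}]
Consider $\det(Y-wI)$ and the entries of $\adj(Y-wI)$ as polynomials in $w$, and discard those that vanish identically. Let $Z_n$ be the set of all their zeros, so that $|Z_n|\le N+N^2(N-1)\le N^3$. By Fubini's theorem,
\[
\int_\C\sum_n\Prob\big(\dist(z,Z_n)\le N^{-3}\big)\,\ud^2z\le\sum_nN^3\cdot\pi N^{-6}<\infty .
\]
So the integrand is finite for almost every $z$. Fix such a $z\ne0$. Since $\E\|Y\|^2\le\E\tr Y^*Y=N$, we have $\Prob(\|Y\|>N^2)\le N^{-3}$. Also $\sum_nNp^K<\infty$. By Lemma \ref{lemma:many-shifts} and the Borel--Cantelli lemma, with probability $1$, for all large $n$,
\[
\dist(z,Z_n)>N^{-3},\qquad\|Y\|\le N^2,\qquad\text{none of $\mathcal E_1,\ldots,\mathcal E_N$ occurs.}
\]

Take such an $n$, large enough that $|z_k-z|\le N^{-4}$ for all $k$. For each $\zeta\in Z_n$, the ratio $|z_k-\zeta|/|z-\zeta|$ lies between $1-1/N$ and $1+1/N$. In particular, $G(z)$ and all the $G(z_k)$ exist. Factoring the numerator and denominator in Cramer's rule gives, for all $i,j,k$,
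\[
|G_{ij}(z)|\le\Big(1+\frac1N\Big)^N\Big(1-\frac1N\Big)^{-(N-1)}|G_{ij}(z_k)|\le e^2|G_{ij}(z_k)| .
\]
For each $j$, since $\mathcal E_j$ fails, some $k$ has $\|G(z_k)e_j\|<1/\delta$. So every column of $G(z)$ has norm at most $e^2/\delta$, and $\|G(z)\|\le e^2\sqrt N/\delta\le\delta^{-2}$ for large $n$.
\end{proof}

\subsection{Proof of Lemma \ref{lemma:potential}}

\begin{proof}[Proof of Lemma \ref{lemma:potential}]
Fix $z\ne0$ for which the conclusion of Theorem \ref{thm:lsv} holds. By Markov's inequality and the Borel--Cantelli lemma, with probability $1$, for all large $n$,
\[
|\det R|^2\le n^2\,\E|\det R|^2\qquad\text{and}\qquad F^{-1}\le n^2\,\E F^{-1}.
\]
Lemmas \ref{lemma:mean} and \ref{lemma:negative} therefore give
\begin{equation}\label{two-sides}
\limsup_{n\to\infty}U_n(z)\le U(z)\le\liminf_{n\to\infty}\frac1N\ln F\qquad\text{a.s.}
\end{equation}
For $x\ge0$, the inequality $\ln(1+x)\le x$ can be rewritten as
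\[
\ln(1+x)\le\big(1+\ln(1+x)\big)\frac x{1+x}.
\]
We apply it with $x=t/s_i^2\le\|R^{-1}\|^2$. By Theorem \ref{thm:lsv} and Lemma \ref{lemma:count}, with probability $1$, for all large $n$,
\begin{align*}
0\le\frac1N\ln F-U_n(z)&=\frac1N\sum_{i=1}^N\ln\Big(1+\frac t{s_i^2}\Big)\\
&\le\big(1+\ln(1+\|R^{-1}\|^2)\big)\,\frac1N\sum_{i=1}^N\frac t{t+s_i^2}
=O\big(n^{-1/16}\ln^4N\big).
\end{align*}
Together with \eqref{two-sides}, this shows that $U_n(z)\to U(z)$ almost surely.
\end{proof}

\begin{remark}
Besides the debts noted above, two others should be recorded. Determinants of random matrices were compared with their means, by way of a regularization, in work on permanent estimators \cite{frz}. The last step in the proof of Lemma \ref{lemma:many-shifts} is an approximate form of Odlyzko's observation \cite{odlyzko} that a random sign vector lies in a given subspace of codimension $K$ with probability at most $2^{-K}$.

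The two steps for which we know no earlier source are the negative moment bound of Lemma \ref{lemma:negative} and the use of many nearby shifts in Theorem \ref{thm:lsv}. That theorem is weaker than the least singular value bounds of \cite{tv08,os}, which are polynomial in $n$ and hold at every $z$. The limit law needs neither of these properties.
\end{remark}

\end{document}
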